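\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defn}[teo]{Definition}
\newtheorem*{teo*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shK}{\mathcal{K}}
\newcommand{\shQ}{\mathcal{Q}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\xx}{\underline{x}}
\newcommand{\yy}{\underline{y}}
\newcommand{\zz}{\underline{z}}
\newcommand{\arr}{\longrightarrow}
\DeclareMathOperator{\Hl}{H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

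\title{Local domains without lim Cohen--Macaulay sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to the question, due to Bhatt, Hochster and Ma, of whether every complete local domain has a lim Cohen--Macaulay sequence of modules. Let $R$ be the completed section ring of an ample and globally generated divisor $H$ on a smooth projective $n$-fold $X$ in characteristic zero. If $(K_X^2-2c_2(X))H^{n-2}>(n+1)H^n$, we prove that Serre's inequality between colength and multiplicity can be improved by a factor larger than $1$, uniformly over all finitely generated $R$-modules. Thus $R$ has no weakly lim Cohen--Macaulay sequence. The numerical bound is optimal, and it improves the known bound for small Cohen--Macaulay modules. We obtain counterexamples of every dimension at least $3$ over $\mathbb{C}$, and of every dimension at least $4$ in mixed characteristic.
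\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $R$ be a complete local domain and let $\xx$ be a system of parameters. Every finitely generated $R$-module $M$ satisfies Serre's inequality
$$
\ell(M/\xx M)\geq e(\xx;M),
$$
and the nonzero modules for which equality holds are the \emph{small Cohen--Macaulay modules}. Hochster conjectured in \cite{Ho73} that they always exist. Bhatt, Hochster and Ma later introduced \emph{lim Cohen--Macaulay sequences}, which are Cohen--Macaulay only asymptotically (see \cite{BHM} and \cite{Ho17}). They proved that these exist in characteristic $p$ when the residue field is perfect, and they asked whether they exist in general. Their existence in mixed characteristic would imply Serre's conjecture on the positivity of intersection multiplicities. A still weaker notion, that of a \emph{weakly lim Cohen--Macaulay sequence}, only requires the ratio of the two sides of Serre's inequality to tend to $1$. Ma used it in \cite{Ma} to prove Lech's conjecture for standard graded base rings.

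\vskip 2mm
Hochster's conjecture has recently been disproved in characteristic zero. Let $X$ be a smooth projective variety of dimension $n\geq 2$ and let $H$ be an ample and globally generated divisor. We write
$$
R(X,H):=\prod_{t\geq 0}\Hl^0(X,\OO_X(tH))
$$
for the completed section ring, and we set
$$
I(X,H):=(K_X^2-2c_2(X))H^{n-2}-(n+1)H^n.
$$
Starting from an observation of Beauville \cite{Be}, Anghel \cite{An1} and Lopez \cite{Lo} deduced from Bogomolov's inequality that there are no Ulrich bundles when $H$ is very ample and $I(X,H)>0$, and they found such pairs. Anghel \cite{An2} then showed that $I(X,H)>0$ excludes all ACM bundles, that is, all graded maximal Cohen--Macaulay modules.

Modules over $R(X,H)$ need not be graded, and the known results about them have stronger hypotheses. For surfaces with $K_X\equiv 4H$ and $I(X,H)>0$, Chen \cite{Ch} proposed a lower bound for the local cohomology of reflexive modules. The manuscript \cite{OAI} excludes small Cohen--Macaulay modules for surfaces with $I(X,H)>3H^2$, and Anghel \cite{An3} extended this to every dimension, under the hypothesis $I(X,H)>3H^n$. We refer to \cite{An3} for an account of these developments.

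\vskip 2mm
Our purpose is to show that the graded condition $I(X,H)>0$ is enough in the local case, and that it excludes the asymptotic notions as well. We prove (see Theorem \ref{main}):

\begin{teo*}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field of characteristic zero, and let $H$ be an ample and globally generated divisor with $I(X,H)>0$. For every system of parameters $\xx$ of $R=R(X,H)$ there exists $\varepsilon>0$ such that
$$
\ell(M/\xx M)\geq(1+\varepsilon)\,e(\xx;M)
$$
for all finitely generated $R$-modules $M$. In particular, $R$ has no weakly lim Cohen--Macaulay sequence, no lim Cohen--Macaulay sequence and no small Cohen--Macaulay module.
\end{teo*}

The hypothesis cannot be relaxed to $I(X,H)\geq 0$, since $I$ vanishes for a hyperplane in $\PP^n$. As far as we know, these are the first complete local domains shown to have no weakly lim Cohen--Macaulay sequence. The obstruction also reaches mixed characteristic, the case which motivated the question (see Theorem \ref{examples}):

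\begin{teo*}
There exist complete normal local domains with no weakly lim Cohen--Macaulay sequence in each of the following cases:
\begin{enumerate}
\item[(i)] over $\mathbb{C}$, with an isolated singularity, in any dimension $\geq 3$;
\item[(ii)] in mixed characteristic, with residue field $\overline{\mathbb{F}}_p$, for any prime $p$ and in any dimension $\geq 4$.
\end{enumerate}
\end{teo*}

The paper is organized as follows. Section 2 collects the facts that we need on multiplicities and on semistable sheaves. Section 3 treats surfaces and contains the main argument. We first spread a local module over a long range of degrees, which produces a sheaf on the surface. Then we compare Harder--Narasimhan filtrations on the surface and on $\PP^2$ through a finite projection. The idea of this comparison is due to Anghel \cite{An2}, who applied it to sheaves whose direct image splits. Our direct image does not split, and the resulting error is of the same order as the main term. We remove it by letting a cut-off slope vary and integrating a differential inequality. In Section 4 we pass to arbitrary dimension and give the examples.

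\section{Preliminaries}

Unless we say otherwise, varieties are defined over an algebraically closed field $k$ of characteristic zero and modules are finitely generated. We denote by $\ell(M)$ the length of a module, and by $\nu_R(M)$ its minimal number of generators over a local ring $R$. Semistability always means $\mu$-semistability of torsion-free sheaves. For a real number $a$ we put $a_+:=\max\{a,0\}$.

\vskip 2mm
\noindent {\bf 2.1. Lim Cohen--Macaulay sequences.}
Let $R$ be a local domain and $\xx$ a system of parameters. The multiplicity of a module $M$ is $e(\xx;M)=e(\xx;R)\rk_R M$. By Serre's theorems on Koszul homology (see \cite[Chapter IV]{Se}),
\begin{equation}\label{chi1}
\chi_1(\xx;M):=\ell(M/\xx M)-e(\xx;M)=\sum_{i\geq 1}(-1)^{i-1}\ell(\Hl_i(\xx;M))\geq 0 .
\end{equation}

\begin{defn}(cf. \cite{BHM} and \cite{Ma}).
A sequence $(M_j)$ of $R$-modules of positive rank is \emph{lim Cohen--Macaulay} if, for some system of parameters $\xx$,
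$$
\lim_{j\to\infty}\frac{\ell(\Hl_i(\xx;M_j))}{\nu_R(M_j)}=0\quad\text{for all } i\geq 1 .
$$
It is \emph{weakly lim Cohen--Macaulay} if $\chi_1(\xx;M_j)/\nu_R(M_j)$ tends to $0$ for some $\xx$.
\end{defn}

A small Cohen--Macaulay module gives a constant lim Cohen--Macaulay sequence. By (\ref{chi1}), a lim Cohen--Macaulay sequence is weakly lim Cohen--Macaulay. These notions are known not to depend on $\xx$. We include a proof of the form of this fact that we use.

\begin{lemma}\label{parameters}
Let $\xx$ and $\yy$ be systems of parameters of a complete local domain $R$. There is a constant $C$ such that $\chi_1(\xx;M)\leq C\chi_1(\yy;M)$ for every module $M$.
\end{lemma}

\begin{proof}
Suppose that $\xx$ and $\yy$ agree in their first $i$ entries. By prime avoidance, there is one element that can replace the entry in position $i+1$ in both systems. Hence it is enough to treat the case $\xx=(\zz,x)$, $\yy=(\zz,y)$.

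Put $\overline{M}=M/\zz M$ and let $P$ run over the minimal primes of $(\zz)$. The associativity formulas for multiplicities (see \cite{Le}) give
\begin{align*}
\ell(\overline{M}/x\overline{M})-\ell(0:_{\overline{M}}x)&=\sum_P e(x;R/P)\,\ell(M_P/\zz M_P),\\
e(\zz,x;M)&=\sum_P e(x;R/P)\,e(\zz;M_P).
\end{align*}
Subtracting, we get
$$
\chi_1(\zz,x;M)=\ell(0:_{\overline{M}}x)+\sum_P e(x;R/P)\,\chi_1(\zz;M_P),
$$
and the same formula holds for $y$. All the terms are nonnegative, and $e(x;R/P)$ and $e(y;R/P)$ are positive and independent of $M$. Finally, choose $q$ with $y^q\in(\zz,x)$. Then $\ell(0:_{\overline{M}}x)\leq\ell(0:_{\overline{M}}y^q)\leq q\,\ell(0:_{\overline{M}}y)$, and the claim follows.
\end{proof}

\begin{lemma}\label{criterion}
Let $R$ be a complete local domain which is finite over a regular local subring $A$ with the same residue field. Assume that there is $\varepsilon_0>0$ such that $\nu_A(M)\geq(1+\varepsilon_0)\rk_A M$ for every $R$-module $M$. Then:
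\begin{enumerate}
\item[(i)] For every system of parameters $\yy$ of $R$ there is $\varepsilon>0$ such that $\ell(M/\yy M)\geq(1+\varepsilon)e(\yy;M)$ for every $R$-module $M$.
\item[(ii)] $R$ has no weakly lim Cohen--Macaulay sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xx$ be a regular system of parameters of $A$. Then $\ell(M/\xx M)=\nu_A(M)$ and $e(\xx;M)=\rk_A M$, so $\chi_1(\xx;M)\geq\varepsilon_0e(\xx;M)$. Both $e(\xx;M)$ and $e(\yy;M)$ are fixed multiples of $\rk_R M$. Hence (i) follows from Lemma \ref{parameters}. By (i),
$$
\nu_R(M)\leq\ell(M/\yy M)=e(\yy;M)+\chi_1(\yy;M)\leq(\varepsilon^{-1}+1)\chi_1(\yy;M),
$$
and this proves (ii).
\end{proof}

\vskip 2mm
\noindent {\bf 2.2. Semistable sheaves and finite covers of the plane.}
For a coherent sheaf $\shG$ on $\PP^2$ and $s\in\mathbb{R}$ we define
$$
\deg_s\shG:=c_1(\shG)-s\rk\shG .
$$
This quantity is additive on exact sequences and nonnegative on torsion sheaves. Let $\shG$ be torsion-free, with Harder--Narasimhan factors of ranks $\rho_j$ and slopes $\mu_j$. We set
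\begin{equation}\label{polygon}
P_{\shG}(s):=\sum_j\rho_j(\mu_j-s)_+=\max_{\shG'\subseteq\shG}\deg_s\shG' .
\end{equation}
The maximum is attained by the step of the filtration made up of the factors of slope $>s$.

\begin{remark}\label{quotients}
Let $\shG$ be a quotient of a direct sum of line bundles of degrees $\geq s$. Then $\shG$ has no nonzero map to a semistable sheaf of slope $<s$. In particular, $\deg_s\shG\geq 0$.
\end{remark}

\begin{teo}[Bogomolov's inequality]\label{bogomolov}(cf. \cite[Theorem 3.4.1]{HL}).
A semistable sheaf $\shQ$ of rank $q$ on a smooth polarized projective surface satisfies
$$
\Delta(\shQ):=c_1(\shQ)^2-2q\ch_2(\shQ)\geq 0 .
$$
\end{teo}

Let now $Y$ be a smooth projective surface and $f:Y\arr\PP^2$ a finite morphism. Let $H$ be the pull-back of a line and put
\begin{equation}\label{theta}
d:=H^2,\qquad \sigma:=K_Y^2-8\chi(\OO_Y),\qquad \theta:=\frac{\sigma-d}{8d}.
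\end{equation}
By Noether's formula, $3\sigma=K_Y^2-2c_2(Y)$, so that $I(Y,H)=3(\sigma-d)$. The next computation is the one behind the obstructions of \cite{An1}, \cite{An2} and \cite{OAI}.

\begin{lemma}\label{defect}
Let $\shQ$ be a torsion-free sheaf on $Y$, and let $\rho$ and $\mu$ be the rank and the slope of $f_*\shQ$. Then $\mu$ is an increasing affine function of the $H$-slope of $\shQ$. If $\shQ$ is semistable with respect to $H$, then
$$
\ch_2(f_*\shQ)\leq\frac{\rho\mu^2}{2}-\theta\rho .
$$
\end{lemma}

\begin{proof}
Let $q=\rk\shQ$ and write $c_1(\shQ)/q-K_Y/2=\beta H+\alpha$ with $\alpha H=0$. The Riemann--Roch formulas on $Y$ and on $\PP^2$ read
\begin{align*}
\chi(\shQ(tH))&=\frac{qd}{2}(t+\beta)^2+\frac{q\alpha^2}{2}-\frac{q\sigma}{8}-\frac{\Delta(\shQ)}{2q},\\
\chi((f_*\shQ)(t))&=\frac{\rho}{2}\Big(t+\mu+\frac32\Big)^2-\frac{\rho}{8}+\ch_2(f_*\shQ)-\frac{\rho\mu^2}{2}.
\end{align*}
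These two polynomials are equal. Therefore $\rho=qd$, $\mu=\beta-3/2$ and
$$
\ch_2(f_*\shQ)-\frac{\rho\mu^2}{2}=-\theta\rho+\frac{q\alpha^2}{2}-\frac{\Delta(\shQ)}{2q}.
$$
We have $\alpha^2\leq 0$ by the Hodge index theorem, and we conclude by Theorem \ref{bogomolov}.
\end{proof}

\begin{remark}\label{cut}
Let $\shE$ be a coherent sheaf on $Y$ and consider the Harder--Narasimhan filtration of $\shE$ modulo torsion. We denote by $\shE_{>s}\subseteq\shE$ the preimage of the step made up of the factors $\shQ$ with $\mu(f_*\shQ)>s$. By the first assertion of Lemma \ref{defect}, and as in (\ref{polygon}), the sheaf $\shE_{>s}$ maximizes $\deg_s f_*\shE'$ among the $\OO_Y$-submodules $\shE'\subseteq\shE$.
\end{remark}

\section{Cones over surfaces}

In this section we keep the notation of (\ref{theta}). We put $S=k[x_0,x_1,x_2]$ and $A=k[[x_0,x_1,x_2]]$, and we call $\nn$ the maximal ideal of $A$, with the convention that $\nn^t=A$ for $t\leq 0$. We fix a commutative graded $S$-algebra $B=\bigoplus_{t\geq 0}B_t$, finite over $S$, whose associated sheaf of algebras on $\PP^2$ is $f_*\OO_Y$. We do not require $B$ to be a domain. Its completion is $R=B\otimes_SA=\prod_tB_t$.

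Choose homogeneous generators $y_0=1,y_1,\dots,y_m$ of the $S$-module $B$, of degrees $d_0=0,d_1,\dots,d_m$. Choose also an integer $c\geq 1$ such that these generators, and a generating set of the $S$-linear relations among them, have degree at most $c$. Our goal is to bound $\nu_A(M)/\rk_AM$ from below in terms of $c$, $m$ and $\theta$ alone.

\begin{lemma}\label{loss}
Let $\shQ$ be a semistable sheaf on $Y$ and $\shG$ a semistable sheaf on $\PP^2$. If $\Hom(f_*\shQ,\shG)\neq 0$, then $\mu(\shG)\geq\mu(f_*\shQ)-c$.
\end{lemma}

\begin{proof}
Let $\psi:f_*\shQ\arr\shG$ be nonzero and consider the map
$$
f_*\shQ\arr\bigoplus_{a=0}^m\shG(d_a),\qquad v\longmapsto(\psi(y_av))_a .
$$
Its kernel is an $f_*\OO_Y$-submodule. So its image is the direct image of a nonzero torsion-free quotient of $\shQ$, and has slope at least $\mu(f_*\shQ)$. Being a subsheaf of $\bigoplus\shG(d_a)$, it has slope at most $\mu(\shG)+c$.
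\end{proof}

\vskip 2mm
\noindent {\bf 3.1. Construction of a sheaf from a local module.}
Let $M$ be an $R$-module and put
$$
g:=\nu_A(M),\qquad N:=\rk_AM,\qquad b:=g-N .
$$
Fix an integer $W>2c$. For $0\leq l<W$ we define
$$
\shF_{\geq l}:=\bigoplus_{j=l}^{W-1}\OO_{\PP^2}(j)^g,\qquad
\shF_-:=\bigoplus_{a=1}^m\bigoplus_{j=1}^{d_a}\OO_{\PP^2}(-j)^g,
$$
and we put $\shF_+:=\shF_{\geq 0}$ and $\shF:=\shF_+\oplus\shF_-$. Notice that $\rk\shF_-\leq cmg$, whatever the value of $W$.

\begin{prop}\label{model}
There exist a subsheaf $\shK\subseteq\shF$ and a coherent sheaf $\shE$ on $Y$ with $f_*\shE=\shF/\shK$, such that:
\begin{enumerate}
\item[(i)] Multiplication by $y_a$ on $f_*\shE$ lifts to a map $T_a:\shF(-d_a)\arr\shF$, with $T_0$ the identity.
\item[(ii)] $\shK(4c)$ is globally generated.
\item[(iii)] Let $\kappa$ be the rank of the image of $\shK$ in $\shF_-$. For $0\leq l\leq W-c$, the image of $\shK$ in $\shF/\shF_{\geq l}$ has rank at most $\kappa+lb$.
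\end{enumerate}
\end{prop}

\begin{proof}
For $t\in\mathbb{Z}$ let
$$
M^t:=\Big(\prod_{i\geq t}B_i\Big)M=\sum_a\nn^{t-d_a}y_aM .
$$
We have $B_iM^t\subseteq M^{t+i}$ and $\nn^tM\subseteq M^t\subseteq\nn^{t-c}M$. Hence
$$
L:=\bigoplus_{t\in\mathbb{Z}}M^t/M^{t+W}
$$
is a graded $B$-module, and $L_t=0$ for $t\leq -W$. We write $[v]_t\in L_t$ for the class of $v\in M^t$.

Let $v_1,\dots,v_g$ generate $M$ over $A$. We claim that $L$ is generated over $S$ by the classes
$$
[v_i]_{-j}\quad(0\leq j<W)\qquad\text{and}\qquad[y_av_i]_j\quad(1\leq j\leq d_a).
$$
Indeed, expanding power series into homogeneous parts, we see that $L$ is generated by the classes $[y_av_i]_j$ with $j\leq d_a$. For $j\leq 0$ we have $M^j=M=\sum Av_i$, so $L_j$ lies in the submodule generated by the classes of the first kind. This proves the claim. We obtain a surjection $F=F_+\oplus F_-\arr L$, where $F_+$ and $F_-$ are the graded free $S$-modules corresponding to $\shF_+$ and $\shF_-$. Call $Z$ its kernel.

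We have no control over the degrees of the generators of $Z$, so we keep only the relations needed for $B$ to act. Lift the multiplication by $y_a$ to an $S$-linear endomorphism $T_a$ of $F$ of degree $d_a$, with $T_0$ the identity. Write $y_ay_{a'}=\sum_es_{aa'e}\,y_e$ with $s_{aa'e}\in S$ homogeneous. Consider the endomorphisms
$$
T_aT_{a'}-\sum_es_{aa'e}T_e\qquad\text{and}\qquad\sum_as_aT_a,
$$
where $\sum s_ay_a=0$ runs over the chosen generating relations. They have degree at most $2c$ and induce zero on $L$. Since $F$ is generated in degrees $\leq c$, the sum $J$ of their images is a submodule of $Z$ generated in degrees $\leq 3c$. Therefore
$$
K:=\sum_aT_aJ
$$
is a submodule of $Z$ generated in degrees $\leq 4c$. It is stable under every $T_a$, because $T_aT_{a'}J\subseteq J+\sum_eT_eJ$. As $J\subseteq K$, the assignment $y_a\mapsto T_a$ defines a homomorphism of $S$-algebras $B\arr\End_S(F/K)$. We let $\shE$ be the sheaf associated to the graded $B$-module $F/K$, and $\shK$ the sheaf associated to $K$. Then (i) and (ii) hold.

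To prove (iii), it is enough to show that the image of $Z\cap F_+$ in $\bigoplus_{j=0}^{l-1}S(j)^g$ has rank at most $lb$. An element of $F_+$ of degree $t\geq 0$ is a family of forms $u_{ij}\in S_{t+j}$, and its image in $L$ is $[\sum u_{ij}v_i]_t$. If the element lies in $Z$, then
$$
\sum_{i,j}u_{ij}v_i\in M^{t+W}\subseteq\nn^{t+W-c}M\subseteq\nn^{t+l}M .
$$
The terms with $j\geq l$ lie in $\nn^{t+l}M$ too. So the family $(u_{ij})_{j<l}$ belongs to the kernel of the surjection
$$
\bigoplus_{j=0}^{l-1}S_{t+j}^g=\nn^tA^g/\nn^{t+l}A^g\arr\nn^tM/\nn^{t+l}M .
$$
As $t\to\infty$, this kernel has dimension $l(g-N)t^2/2+O(t)$, which gives the bound.
\end{proof}

\vskip 2mm
\noindent {\bf 3.2. Variation of the slope.}
Throughout this subsection we assume that $\theta>0$ and $N>0$. Until the proof of Theorem \ref{surfaces} we also assume that
\begin{equation}\label{small}
W(W+4c)\,b\leq N .
\end{equation}
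In particular $g\leq 2N$ and $\kappa\leq\rk\shF_-\leq 2cmN$.

For a real number $s\geq 0$, let $\shK_s\subseteq\shF$ be the preimage of $f_*\shE_{>s}$, and define
$$
\varphi(s):=P_{\shF}(s)-\deg_s\shK_s-s\kappa .
$$
This function is continuous and piecewise linear. We first show that it is bounded independently of $W$. Put $C_1:=2c^2+8c^2m+1$.

\begin{lemma}\label{bounded}
For $0\leq s\leq W-2c$ we have
$$
0\leq\varphi(s)\leq C_1N\qquad\text{and}\qquad\rk(\shF/\shK_s)\geq(s-1-C_1)N .
$$
\end{lemma}

\begin{proof}
The image of $\shK_s$ in $\shF_-$ has rank at least $\kappa$, because $\shK\subseteq\shK_s$, and it has nonpositive degree. Hence $\deg_s\shK_s\leq\deg_s(\shK_s\cap\shF_+)-s\kappa$. By (\ref{polygon}),
\begin{equation}\label{lower}
\varphi(s)\geq P_{\shF}(s)-\deg_s(\shK_s\cap\shF_+)\geq 0 .
\end{equation}

For the upper bound, put $l=\lceil s\rceil+c\leq W-c$ and
$$
\shU:=\sum_aT_a(\shF_{\geq l}(-d_a)),
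$$
so that $\shF_{\geq l}\subseteq\shU\subseteq\shF$. The sheaf $(\shU+\shK)/\shK$ is the $f_*\OO_Y$-submodule of $f_*\shE$ generated by the image of $\shF_{\geq l}$. By Remark \ref{cut},
$$
\deg_s\shK_s\geq\deg_s(\shU+\shK)=\deg_s\shF_{\geq l}+\deg_s(\shU/\shF_{\geq l})+\deg_s\big((\shU+\shK)/\shU\big).
$$
Let us estimate the three terms.
\begin{itemize}
\item The first equals $P_{\shF}(s)-g\sum_{s\leq j<l}(j-s)$, which is at least $P_{\shF}(s)-c^2g$.
\item The second is nonnegative by Remark \ref{quotients}, since $l-d_a\geq s$ for all $a$.
\item The sheaf in the third is a quotient of the image of $\shK$ in $\shF/\shF_{\geq l}$. By Proposition \ref{model} and Remark \ref{quotients}, it has rank at most $\kappa+lb$ and its $\deg_{-4c}$ is nonnegative. So the third term is at least $-(s+4c)(\kappa+lb)$.
\end{itemize}
Adding up and using (\ref{small}), we get
$$
\varphi(s)\leq c^2g+4c\kappa+(s+4c)lb\leq C_1N .
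$$

Finally, let $\shF'=\bigoplus_{0\leq j\leq s-1}\OO_{\PP^2}(j)^g$, and let $q$ be the rank of the image of the projection $\shK_s\cap\shF_+\arr\shF'$. The image has $\deg_s\leq -q$ and the kernel has $\deg_s\leq P_{\shF}(s)$. By (\ref{lower}), $q\leq\varphi(s)\leq C_1N$. Therefore
$$
\rk(\shF/\shK_s)\geq\rk\big(\shF_+/(\shK_s\cap\shF_+)\big)\geq\rk\shF'-q\geq(s-1-C_1)N. \qedhere
$$
\end{proof}

On the other hand, Bogomolov's inequality forces $\varphi(w)$ to exceed the mean of the earlier values of $\varphi$ when $w$ is large. Put $C_2:=\theta(1+C_1)+4c(C_1+2c^2m)$.

\begin{prop}\label{growth}
For $0\leq w\leq W-2c$ we have
$$
\int_0^w\big(\varphi(w)-\varphi(s)\big)\,ds\geq(\theta w-C_2)N .
$$
\end{prop}

\begin{proof}
Consider the exact sequence of torsion-free sheaves
\begin{equation}\label{sequence}
0\arr\shK_w\arr\shF\arr f_*(\shE/\shE_{>w})\arr 0 .
\end{equation}
Let $\shQ_i$ be the Harder--Narasimhan factors of $\shE/\shE_{>w}$ on $Y$, and let $\rho_i$ and $\mu_i\leq w$ be the rank and the slope of $f_*\shQ_i$. Let $\rho'_j$ and $\mu'_j$ be the ranks and the slopes of the Harder--Narasimhan factors of $\shK_w$ on $\PP^2$. Let $\lambda$ run over the degrees of the line bundles which form $\shF$, counted with multiplicity.

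All these slopes are at least $-4c$. This is clear for the $\lambda$. It holds for the $\mu_i$ because the direct image of the last factor is a quotient of $\shF$. For the $\mu'_j$, recall that $\shK_w$ is an extension of $f_*\shE_{>w}$ by $\shK$. Neither of these has a nonzero map to a semistable sheaf of slope $<-4c$, by Lemma \ref{loss} and by Proposition \ref{model}(ii) respectively.

We define
$$
z(s):=\sum_i\rho_i(\mu_i-s)_++P_{\shK_w}(s)-P_{\shF}(s).
$$
For $a\geq -4c$ we have $\int_{-4c}^\infty(a-s)_+\,ds=(a+4c)^2/2$. Since rank and degree are additive in (\ref{sequence}), it follows that
$$
\int_{-4c}^\infty z(s)\,ds=\frac12\sum_i\rho_i\mu_i^2+\frac12\sum_j\rho'_j(\mu'_j)^2-\frac12\sum\lambda^2 .
$$
The last term is $\ch_2(\shF)=\sum_i\ch_2(f_*\shQ_i)+\ch_2(\shK_w)$. We apply Lemma \ref{defect} to the $\shQ_i$ and Theorem \ref{bogomolov} to the factors of $\shK_w$. Together with Lemma \ref{bounded}, this yields
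\begin{equation}\label{integral}
\int_{-4c}^\infty z(s)\,ds\geq\theta\rk(\shF/\shK_w)\geq\theta(w-1-C_1)N .
\end{equation}

Now we bound $z(s)$ from above in three ranges.
\begin{itemize}
\item \emph{The range $s\geq w$.} The sum over $i$ vanishes, and $P_{\shK_w}\leq P_{\shF}$ by (\ref{polygon}). So $z(s)\leq 0$.

\item \emph{The range $0\leq s\leq w$.} By the definition of $\shK_s$,
\begin{align*}
\sum_i\rho_i(\mu_i-s)_+&=\deg_s\shK_s-\deg_s\shK_w\\
&=\deg_s\shK_s-\deg_w\shK_w-(w-s)\rk\shK_w .
\end{align*}
Let $\shG\subseteq\shK_w$ be the step of the Harder--Narasimhan filtration made up of the factors of slope $>s$. As $s\geq 0$, it maps to zero in $\shF_-$, so $\rk\shG\leq\rk\shK_w-\kappa$. Hence
$$
P_{\shK_w}(s)=\deg_w\shG+(w-s)\rk\shG\leq P_{\shF}(w)+(w-s)(\rk\shK_w-\kappa).
$$
Combining the two formulas, we obtain
\begin{align*}
z(s)&\leq\deg_s\shK_s-\deg_w\shK_w+P_{\shF}(w)-P_{\shF}(s)-(w-s)\kappa\\
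&=\varphi(w)-\varphi(s).
\end{align*}
In particular $z(0)\leq C_1N$, by Lemma \ref{bounded}.

\item \emph{The range $-4c\leq s\leq 0$.} We use the identity $(a-s)_+=(a-s)+(s-a)_+$ and, once more, the additivity of rank and degree. They give
$$
z(s)=\sum_i\rho_i(s-\mu_i)_++\sum_j\rho'_j(s-\mu'_j)_+-\sum(s-\lambda)_+ .
$$
The first two sums are nondecreasing in $s$. Therefore
$$
z(s)\leq z(0)+\sum(-\lambda)_+\leq z(0)+c\rk\shF_-\leq(C_1+2c^2m)N .
$$
\end{itemize}
Inserting the three bounds into (\ref{integral}) gives the statement.
\end{proof}

These two estimates are incompatible for large $W$, and this gives the main result of the section:

\begin{teo}\label{surfaces}
Assume that $K_Y^2-8\chi(\OO_Y)>H^2$. Then there exists $\varepsilon_0>0$ such that every $R$-module $M$ satisfies
$$
\nu_A(M)\geq(1+\varepsilon_0)\rk_AM .
$$
\end{teo}

\begin{proof}
The hypothesis says that $\theta>0$. The constants $C_1$ and $C_2$ depend only on $c$, $m$ and $\theta$. So we can fix, independently of $M$, an integer $W>2c$ such that
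$$
\theta\log(W-2c)>C_1+C_2 .
$$
We claim that $\varepsilon_0=1/(W(W+4c))$ works. Otherwise there is a module $M$ with $N>0$ which satisfies (\ref{small}). For $1\leq w\leq W-2c$, consider the mean value
$$
\Phi(w):=\frac1w\int_0^w\varphi(s)\,ds .
$$
By Lemma \ref{bounded}, $0\leq\Phi(w)\leq C_1N$. By Proposition \ref{growth},
$$
\Phi'(w)=\frac{1}{w^2}\int_0^w\big(\varphi(w)-\varphi(s)\big)\,ds\geq\Big(\frac{\theta}{w}-\frac{C_2}{w^2}\Big)N .
$$
Integrating from $1$ to $W-2c$, we get $C_1\geq\theta\log(W-2c)-C_2$. This contradicts the choice of $W$.
\end{proof}

\section{Cones of arbitrary dimension}

We now deduce the two theorems of the introduction. Recall that, if $H$ is an ample divisor on a smooth projective $n$-fold $X$, then $R(X,H)$ is a complete normal local domain of dimension $n+1$, regular away from its closed point.

\vskip 2mm
\noindent {\bf 4.1. Reduction to surfaces.}
The inequality of Theorem \ref{surfaces} involves no depth condition, so it lifts directly from a linear section.

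\begin{teo}\label{main}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ and let $H$ be an ample and globally generated divisor such that
$$
(K_X^2-2c_2(X))H^{n-2}>(n+1)H^n .
$$
For every system of parameters $\xx$ of $R(X,H)$ there exists $\varepsilon>0$ such that $\ell(M/\xx M)\geq(1+\varepsilon)e(\xx;M)$ for all $R(X,H)$-modules $M$. In particular, $R(X,H)$ has no weakly lim Cohen--Macaulay sequence.
\end{teo}

\begin{proof}
Let $x_0,\dots,x_n$ be general sections of $\OO_X(H)$. They have no common zero, so the section ring $B_X=\bigoplus_t\Hl^0(X,\OO_X(tH))$ is finite over $k[x_0,\dots,x_n]$, and $R(X,H)$ is finite over $A_X=k[[x_0,\dots,x_n]]$. By Bertini's theorem, $x_3,\dots,x_n$ cut out a smooth connected surface $Y$. The sections $x_0,x_1,x_2$ define a finite morphism $f:Y\arr\PP^2$. The ring $B=B_X/(x_3,\dots,x_n)$ is as in Section 3, and its completion is $R(X,H)/(x_3,\dots,x_n)$.

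The normal bundle of $Y$ in $X$ is $\OO_Y(H)^{n-2}$. Computing $2\ch_2$ of the tangent bundle, we find
$$
K_Y^2-2c_2(Y)=(K_X^2-2c_2(X))H^{n-2}-(n-2)H^n .
$$
Hence $I(Y,H|_Y)=I(X,H)>0$, and Theorem \ref{surfaces} provides a constant $\varepsilon_0$ for $B$.

Given an $R(X,H)$-module $M$, put $\overline{M}=M/(x_3,\dots,x_n)M$. The rank of $\overline{M}$ over $A=k[[x_0,x_1,x_2]]$ is the dimension of the fibre of $M$ at the prime $(x_3,\dots,x_n)$ of $A_X$. By semicontinuity, it is at least $\rk_{A_X}M$. Therefore
\begin{equation}\label{gap}
\nu_{A_X}(M)=\nu_A(\overline{M})\geq(1+\varepsilon_0)\rk_A\overline{M}\geq(1+\varepsilon_0)\rk_{A_X}M ,
\end{equation}
and we conclude by Lemma \ref{criterion}.
\end{proof}

\vskip 2mm
\noindent {\bf 4.2. Examples and mixed characteristic.}
We use Hirzebruch's surfaces \cite{Hi}, with the polarizations found by Anghel. Embed $\PP^2$ in $\PP^5$ by the six linear forms $u,v,w,u-v,u-w,v-w$, and take the preimage of this plane under the map which raises the coordinates to the $r$-th power. Let $Y_r$ be the blow-up of this surface along its reduced singular locus. Denote by $D_r$ the pull-back of a hyperplane and by $E_r$ the exceptional divisor, and put $H_r=3D_r-E_r$. By construction, the pair $(Y_r,H_r)$ is defined over $\mathbb{Q}$.

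\begin{prop}(cf. \cite[\S 7.2]{An1} and \cite[\S 4]{An3}).\label{quadrangle}
For $r\geq 6$, the surface $Y_r$ is smooth and connected, $H_r$ is very ample, and
$$
H_r^2=5r^3,\qquad K_{Y_r}^2-8\chi(\OO_{Y_r})=\frac{r^3(r^2-10)}{3}.
$$
\end{prop}

As in \cite[Corollary 5.3]{An2}, we pass to dimension $n\geq 2$ by taking $X=Y_r\times\PP^{n-2}$ and $H=H_r\boxtimes\OO(1)$. With $d$ and $\sigma$ the two invariants of Proposition \ref{quadrangle}, we have
\begin{equation}\label{product}
I(X,H)=3\sigma+(n-1)\binom{n-2}{2}d-(n+1)\binom n2d=3\big(\sigma-(n-1)^2d\big).
\end{equation}
This is positive as soon as $r^2>15(n-1)^2+10$.

\begin{teo}\label{examples}
Let $n\geq 2$ be an integer and $p$ a prime.
\begin{enumerate}
\item[(i)] There is a complete normal local $\mathbb{C}$-domain of dimension $n+1$, with an isolated singularity, which has no weakly lim Cohen--Macaulay sequence.
\item[(ii)] There is a complete normal local domain of mixed characteristic and dimension $n+2$, with residue field $\overline{\mathbb{F}}_p$, which has no weakly lim Cohen--Macaulay sequence.
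\end{enumerate}
\end{teo}

\begin{proof}
Fix $r$ such that (\ref{product}) is positive. Then (i) follows from Theorem \ref{main}.

(ii) Let $V$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$, let $k_0$ be its fraction field, and let $k$ be an algebraic closure of $k_0$. Consider the same pair $(X,H)$ over $k_0$, with section ring $B_X$. Since $k_0$ is infinite, the general sections $x_0,\dots,x_n$ in the proof of Theorem \ref{main} can be chosen over $k_0$.

Let $B'$ be the integral closure of $V[x_0,\dots,x_n]$ in the normal domain $B_X$. It is a normal graded domain, finite over $V[x_0,\dots,x_n]$, with $B'_0=V$ and $B'[1/p]=B_X$. Put $A'=V[[x_0,\dots,x_n]]$ and
$$
R':=B'\otimes_{V[x_0,\dots,x_n]}A'=\prod_{t\geq 0}B'_t .
$$
This is a complete local domain of dimension $n+2$, finite over $A'$, with residue field $\overline{\mathbb{F}}_p$. It is normal because the homomorphism $V[x_0,\dots,x_n]\arr A'$ is regular.

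Let $M$ be an $R'$-module and let $A_X=k[[x_0,\dots,x_n]]$. The ring $R'\otimes_{A'}A_X$ is the completed section ring of $(X,H)$ over $k$, and $M\otimes_{A'}A_X$ is a module over it. Extension of scalars along the inclusion of domains $A'\subset A_X$ preserves the rank and does not increase the number of generators. So (\ref{gap}) gives
$$
\nu_{A'}(M)\geq\nu_{A_X}(M\otimes_{A'}A_X)\geq(1+\varepsilon_0)\rk_{A'}M ,
$$
and Lemma \ref{criterion} finishes the proof.
\end{proof}

\begin{remark}
Theorem \ref{main} also gives new rings without small Cohen--Macaulay modules. For surfaces, the criterion of \cite{OAI} is $\sigma>2d$, while ours is $\sigma>d$.
\begin{itemize}
\item The pair $(Y_6,H_6)$ has $d=1080$ and $\sigma=1872$. This confirms the example proposed by Chen in \cite{Ch}.
\item The ball quotient attached to the dual Hesse arrangement with exponent $5$ has a very ample divisor $H$ with $d=24\cdot 5^6$ and $\sigma=37\cdot 5^6$, and its canonical class is not proportional to $H$ (see \cite[\S 4]{An3}). It satisfies the hypothesis of Theorem \ref{main}, but not those of \cite{Ch} or \cite{OAI}.
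\end{itemize}
\end{remark}

\begin{remark}
Theorem \ref{examples} shows that Serre's positivity conjecture cannot be proved by constructing lim Cohen--Macaulay sequences over all complete local domains. It does not contradict that conjecture. Our method says nothing about three-dimensional domains of mixed characteristic.
\end{remark}

\end{document}
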